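\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathrm V}
\newcommand{\CC}{\mathcal C}
\newcommand{\GEN}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{pr}
\newenvironment{proofof}[1]{\par\noindent\textit{Proof of #1.}}{\qed\par\bigskip}

\begin{document}
\title[The Subgroup Isomorphism Problem]{The Subgroup Isomorphism Problem: \\ A negative answer for every non-nilpotent group}
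\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kimmerle asked which finite groups $U$ have the following property: whenever $U$ embeds in the normalized units of the integral group ring of a finite group $G$, it embeds in $G$. We prove that only nilpotent groups can have this property. In particular it fails for the symmetric group of degree $3$, which is the smallest group for which it can fail.

The units are constructed from double action characters which are integral combinations of permutation characters. We make their multiplicities non-negative by averaging in wreath products. The unwanted subgroups are then removed by non-split extensions which split inside the group algebra.
\end{abstract}

\maketitle

\section{Finite subgroups of units of integral group rings}

All groups in this paper, except unit groups, are finite. For a group $G$ and a commutative ring $R$ let $\V(RG)$ be the group of units of augmentation $1$ in $RG$. If $G$ is abelian then $G$ contains every finite subgroup of $\V(\Z G)$ \cite{Higman}, and if $G$ is nilpotent then every such subgroup is conjugate in $\Q G$ to a subgroup of $G$ \cite{Weiss}. For general $G$ rational conjugacy fails, even for cyclic subgroups \cite{EM}. Kimmerle proposed to ask only for an isomorphism, and to fix the subgroup instead of the group.

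\begin{quote}
\textbf{Subgroup Isomorphism Problem (SIP):} \cite{Ari} (see also \cite[Section~2]{Survey}) For which groups $U$ is it true that every group $G$ such that $\V(\Z G)$ has a subgroup isomorphic to $U$ has itself a subgroup isomorphic to $U$?
\end{quote}

We say that (SIP) \emph{holds} for these groups $U$. It holds for cyclic groups of prime power order \cite{CL}, for $C_p\times C_p$ with $p$ prime \cite{Kimmerle,HertweckCpCp} and for $C_4\times C_2$ \cite{Margolis}. The negative answers in the literature derive, as far as we know, from Hertweck's non-isomorphic groups with isomorphic integral group rings \cite{HertweckIso}, which have order $2^{21}\cdot 97^{28}$.

More is known if $G$ is solvable. Then the answer is positive for cyclic $U$ \cite{HertweckOrders}. Pacifici, del R\'{\i}o and Vergani proved the same for the Frobenius groups $U=C_p\rtimes C_{q^a}$ with $p$ and $q$ prime \cite[Theorem~D]{PRV}. For arbitrary $G$, Verbeken showed that a Frobenius group of order $pq$, with kernel of order $p$, in $\V(\Z G)$ forces an element of order $q$ of $G$ to normalize a subgroup of order $p$. He pointed out that this does not produce a Frobenius subgroup of $G$ \cite{Verbeken}.

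In Section~\ref{SecClassMaps} we give criteria for the existence of groups of units with prescribed partial augmentations, and in Section~\ref{SecExtensions} we construct the group extensions which we need. Section~\ref{SecFrobenius} deals with Frobenius groups with abelian kernel and complement of prime order. Section~\ref{SecTwoPrimes} contains a second construction, which applies to arbitrary groups. In Section~\ref{SecProof} we combine the two to settle (SIP) for all groups which are not nilpotent.

\begin{theorem}\label{Main}
For every non-nilpotent group $U$ there is a group $G$ such that $U$ is isomorphic to a subgroup of $\V(\Z G)$ but not to a subgroup of $G$.
\end{theorem}

By the results quoted above, (SIP) holds for all groups of order at most $5$. Hence Theorem~\ref{Main} has the following consequence.

\begin{corollary}\label{CorS3}
The least order of a group for which \emph{(SIP)} fails is $6$, and it is attained by $S_3$.
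\end{corollary}

\section{Realizing class maps by units}\label{SecClassMaps}

Our general strategy is the one of Eisele and Margolis \cite{EM}: prescribe a double action character, construct a lattice affording it at each prime, and remove the class group obstruction. Expressing such a character through permutation characters, so that its multiplicities become linear expressions, is a technique of \cite{CW} and \cite{PAP}.

A homomorphism $\phi:U\to\V(RG)$ makes $RG$ into an $R(U\times G)$-module $[\phi]$ by $(u,g)x=\phi(u)xg^{-1}$. Its character, also denoted $[\phi]$, is
$$(u,g)\mapsto |C_G(g)|\,\varepsilon_g(\phi(u)),$$
where $\varepsilon_g$ is the sum of the coefficients at the conjugates of $g$ \cite[Section~38]{Sehgal}.

By a \emph{class map} we mean a map $f:U\to G$ which preserves orders and sends conjugate elements to conjugate elements. Put $\chi_f(u,g)=|C_G(g)|$ if $g$ is conjugate to $f(u)$, and $\chi_f(u,g)=0$ otherwise. Let $R$ be $\Q$, $\R$ or the ring $\Z_\ell$ of $\ell$-adic integers. We say that $f$ is \emph{realized over $R$} if $\chi_f=[\phi]$ for some $\phi:U\to\V(RG)$. For this it is enough that $\chi_f$ is afforded by an $R(U\times G)$-lattice which is projective over $RG$, since such a lattice is free of rank one over $RG$.

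Given a prime $\ell$, let $k$ be an algebraic closure of $\F_\ell$. Simple modules are taken over $k$, the projective cover of $S$ is $P(S)$, and $\beta_S$ is its Brauer character. Ordinary characters are included by taking for $\ell$ a prime not dividing the group order. If $X$ is a $\Z_\ell(U\times G)$-lattice which is projective over $G$, and $S$ is a $kG$-module, we write $X(S)$ for the $kU$-module $X\otimes_{\Z_\ell G}S$. So $[\phi](S)$ is $S$ with $U$ acting through $\phi$. We extend this notation to virtual lattices. For $\chi_f$ the corresponding Brauer character is $\beta_S\circ f$. Both $\chi_f$ and the character $\chi_X$ of $X$ vanish at $(u,g)$ if $u$ is $\ell$-regular and $g$ is not.

\begin{lemma}\label{Local}
Let $X$ be a $\Z_\ell(U\times G)$-lattice which is projective over $G$.
\begin{enumerate}
\item\label{LocalMult} For simple modules $W$ of $U$ and $S$ of $G$, the multiplicity of $P(W)$ as a summand of $X(S)$ equals that of $P(W)\otimes P(S^*)$ in $k\otimes X$.
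\item\label{LocalCrit} Let $\chi$ be a generalized character with values in $\Q_\ell$ which agrees with $\chi_X$ on the $\ell$-singular elements. Then $\chi-\chi_X$ is the character of a virtual projective module $\Pi$. If the negative part of $\Pi(S)$ is a summand of $X(S)$ for every simple $S$, then $\chi$ is afforded by a lattice which is projective over $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The largest quotient of $k\otimes X$ which is semisimple over $G$ is $\bigoplus_S X(S)\otimes S^*$. If $P$ is a projective summand of $X(S)$, then the natural map from $P\otimes P(S^*)$ to this quotient lifts to $k\otimes X$. The lift is a map of projective $kG$-modules which is injective on heads. So it is injective, and it splits because projective modules are injective. The other inequality in \eqref{LocalMult} is clear.

The first assertion of \eqref{LocalCrit} is \cite[Theorem~37]{Serre}. Projective summands of $k\otimes X$ come from projective summands of $X$. So by \eqref{LocalMult} the negative part of $\Pi$ is a summand of $X$, and we can replace it by the positive part.
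\end{proof}

The next proposition is a variant of the local-global argument of \cite{EM}.

\begin{proposition}\label{Global}
Let $f:U\to G$ be a class map which is realized over $\R$ and over every $\Z_\ell$. Assume that for every $\chi\in\Irr(G)$ the character $\chi\circ f$ has a linear constituent with values in $\{\pm1\}$. Then $U$ embeds in $\V(\Z(G\wr C_v))$ for every odd prime $v$.
\end{proposition}

\begin{proof}
The hypotheses persist if we replace $G$ by $G\wr C_v$, mapping $U$ into the first coordinate. After this replacement $G$ has no irreducible character of degree $2$, so $\Q G$ satisfies the Eichler condition.

The character $\chi_f$ is rational valued and is afforded over every completion of $\Q$. A Schur index is the least common multiple of the local indices, so $\chi_f=[\phi]$ for some $\phi:U\to \V(\Q G)$. Moreover there are units $\xi_\ell$ of $\Q_\ell G$, almost all equal to $1$, with $\xi_\ell^{-1}\phi(U)\xi_\ell\subseteq\Z_\ell G$.

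By hypothesis there is an idempotent $e$ of $\Q G$, non-zero in every simple component, such that in each component $\phi(u)e=e\phi(u)=\pm e$ for all $u\in U$. Thus $\phi(U)$ is centralized by $y+1-e$ for every unit $y$ of $e\Q_\ell Ge$. Reduced norms over $\ell$-adic fields are surjective. So after multiplying on the left by such elements we may assume that every $\xi_\ell$ has reduced norm $1$.

The locally free right ideal with completions $\xi_\ell\Z_\ell G$ then has trivial class \cite{Frohlich}. By Jacobinski's Cancellation Theorem \cite[Theorem~51.24]{CR} it is of the form $x\Z G$. It is stable under $\phi(U)$, so $x^{-1}\phi(U)x\subseteq\V(\Z G)$. Finally $\phi$ is injective, as $\chi_f(u,1)=0$ for $u\ne1$.
\end{proof}

To verify the hypothesis of Lemma~\ref{Local} we need free summands. For a non-zero $kE$-module $W$ let $\nu_E(W)\dim W$ be the codimension of a largest free summand of $W$. Then
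\begin{equation}\label{nu}
\nu_E(W\otimes W')\le\nu_E(W)\nu_E(W')\quad\text{and}\quad |\beta_W(x)|\le\nu_E(W)\dim W
\end{equation}
for every $\ell$-regular $x\in E\setminus\{1\}$.

\begin{lemma}\label{SL}
Let $d\ge3$, let $r\neq\ell$ be a prime and let $E$ be a subgroup of the lower right block $\SL(d-1,r)$ of $L=\SL(d,r)$. Then $\nu_E(\theta)\le(2d+|E|)/r$ for every non-trivial simple $kL$-module $\theta$.
\end{lemma}

\begin{proof}
Let $R_i$ and $K_j$ be the groups generated by the elementary matrices of the $i$-th row and the $j$-th column. The normalizer of $R_i$ is transitive on the non-trivial characters of $R_i$, so they all have the same multiplicity in $\theta$. For $i\ne j$, a proportion less than $1/r$ of them is trivial on $R_i\cap K_j$. Hence the fixed space $\theta^{R_i}$ has codimension at most $(\dim\theta)/r$ in $\theta^{R_i\cap K_j}$, and so has $\theta^{K_j}$.

Choosing $j\notin\{1,i\}$ we see that $\theta^{R_1}\cap\theta^{R_i}$ has codimension at most $2(\dim\theta)/r$ in $\theta^{R_1}$. As the $R_i$ generate $L$, we get $\dim\theta^{R_1}\le 2d(\dim\theta)/r$. Each non-trivial element of $E$ fixes a proportion less than $1/r$ of the non-trivial characters of $R_1$. The weight spaces in the regular $E$-orbits form a free summand, and the bound follows.
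\end{proof}

\section{Extensions with few elements of small order}\label{SecExtensions}

It is easy to destroy a subgroup by passing to a non-split extension (see e.g.\ \cite[Remark~3.4]{PRV}). In this section we show how to do so without losing the units over $\R$ or at the other primes.

Let $H$ be a group, $q$ a prime and $\CC$ a set of non-trivial cyclic $q$-subgroups of $H$ which is closed under conjugation. Call a subgroup of $H$ \emph{admissible} if it contains no member of $\CC$.

\begin{lemma}\label{Extension}
For every $n\geq 1$ there are two epimorphisms $G\to H$, said to be of \emph{abelian type} and of \emph{Heisenberg type}, with the following properties. In both cases the kernel $N$ is a $q$-group, and $G$ has a distinguished family of subgroups, called \emph{flat}.
\begin{enumerate}
\item\label{ExtOrder} Every preimage of a generator of a member of $\CC$ has order greater than $n$.
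\item\label{ExtFlat} Subgroups and conjugates of flat subgroups are flat. Every admissible subgroup is the isomorphic image of a flat subgroup, which is unique up to conjugation by $N$.
\item\label{ExtAb} For the abelian type, $N$ is abelian. A linear character of $N$ which is invariant under $B\le H$ extends to a linear character of the preimage of $B$ which is trivial on its flat subgroups.
\item\label{ExtHeis} For the Heisenberg type, let $R=\R$ or $R=\Z_\ell$ with $\ell\ne q$. There is a homomorphism $\Sigma:H\to\V(RG)$ such that $\Sigma(h)$ is supported on the preimages of $h$. Its restriction to an admissible subgroup is conjugate to the flat lift by a unit of $RN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $c$ with $q^c>n^2$. We first choose a $q$-group $T$ with a subgroup $T_0$ of index $q$ such that all the elements of $T\setminus T_0$ have order greater than $n$. For the abelian type let $T$ be cyclic of order $q^c$. For the Heisenberg type let $T_0=\GEN{a,b}$ be the group of unitriangular $3\times3$-matrices over $\Z/q^c\Z$, with $z=[a,b]$. Let $T=T_0\GEN y$, where $y$ is central and $y^q=z$. Suppose that $a^ib^jy^l$ has order $q^w\le n$. Then $q^{c-w}$ divides $i$ and $j$, so $a^i$ and $b^j$ commute and have order dividing $q^w$. Hence $y^{lq^w}=1$, so $q\mid l$ and the element lies in $T_0$.

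Let $\Omega$ and $\Omega^+$ be the disjoint unions of the coset spaces $H/C$ and $H/C^q$ respectively, where $C$ runs through representatives of the classes in $\CC$. Identify each $C/C^q$ with $C_q=T/T_0$. Then $C_q$ acts freely on $\Omega^+$ with quotient $\Omega$, and this action commutes with $H$. This gives a homomorphism $\rho:H\to C_q\wr\Sym(\Omega)$. Let $G$ be the pullback of $T\wr\Sym(\Omega)\to C_q\wr\Sym(\Omega)$ along $\rho$, so that $N=T_0^\Omega$. Call a subgroup of $G$ flat if its projection to $T\wr\Sym(\Omega)$ is conjugate under $T^\Omega$ to a subgroup of $\Sym(\Omega)$.

\eqref{ExtOrder} Such a preimage fixes a point of $\Omega$, and its entry at that point lies outside $T_0$.

\eqref{ExtFlat} If $E$ is admissible, then the stabilizer in $E$ of a point of $\Omega$ acts trivially on the fibre over it. So $\Omega^+\to\Omega$ has an $E$-equivariant section. This means that $\rho(h)=\bar x\pi_h\bar x^{-1}$ for all $h\in E$, where $\pi_h$ is the permutation induced by $h$ and $\bar x$ is the image in $C_q^\Omega$ of some $x\in T^\Omega$. Then $h\mapsto(x\pi_hx^{-1},h)$ is a flat lift. If $x'$ gives another one, then $\bar x^{-1}\bar x'$ is constant on the $E$-orbits. Multiplying $x$ by an element which is constant on the orbits, we may assume that $\bar x=\bar x'$. Then $x'x^{-1}\in N$ conjugates one lift to the other.

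\eqref{ExtAb} The character is given by characters $\lambda_\omega$ of $T_0$ which depend only on the $B$-orbit of $\omega$. Extend them to $T$, keeping this property, and map $(x_\omega)\pi$ to $\prod_\omega\lambda_\omega(x_\omega)$.

\eqref{ExtHeis} We claim that $z$ has a $q$-th root $y_0$ in $\V(RT_0)$. The ring $RT_0$ is a product of matrix rings over commutative rings and, possibly if $R=\R$ and $q=2$, over the quaternions. In each factor $z$ is a scalar. Where $z=1$ we take $y_0=1$. Where $z\ne1$ the factor is not commutative, because $z$ is a commutator. In a quaternion factor $z=-1$ is a square. In any other factor the size of the matrices is a non-trivial power of $q$, and we take a block sum of companion matrices of $x^q-z$. This proves the claim.

Now $y_1=yy_0^{-1}$ is a normalized unit of order $q$ supported on $yT_0$. Sending $yT_0\in C_q$ to $y_1$ in each coordinate gives a homomorphism $\Sigma_0$ from $C_q\wr\Sym(\Omega)$ to $\V(R(T\wr\Sym(\Omega)))$. Put $\Sigma(h)=\Sigma_0(\rho(h))\otimes h$. With the notation of the proof of \eqref{ExtFlat}, the unit $\Sigma_0(\bar x)x^{-1}\in RN$ conjugates the flat lift to $\Sigma|_E$.
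\end{proof}

\begin{corollary}\label{Lift}
Let $G\to H$ be of Heisenberg type, let $H_1\to H$ be a homomorphism and put $G_1=G\times_HH_1$. Let $f:U\to H_1$ be a class map such that each $\GEN{f(u)}$ has admissible image in $H$, and let $\tilde f:U\to G_1$ be given by the flat lifts. If $f$ is realized over $\R$, or over $\Z_\ell$ with $\ell\ne q$, then so is $\tilde f$. Moreover, for every character $\chi$ of $G_1$ there is a character $\chi'$ of $H_1$ with $\chi\circ\tilde f=\chi'\circ f$.
\end{corollary}

\begin{proof}
The map $\Sigma$ induces an algebra homomorphism $RH_1\to RG_1$ which sends $f(u)$ to a conjugate of $\tilde f(u)$. An algebra homomorphism preserves sums of additive commutators, and partial augmentations describe an element modulo these. So it suffices to compose with this homomorphism.
\end{proof}

\section{Frobenius groups}\label{SecFrobenius}

Fix distinct primes $p$ and $q$, a power $e>1$ of $p$ and an integer $n\geq 1$. We consider the following property of a group $G$.
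\begin{quote}
$(*)$ If a $q$-element $x\in G$ of order at most $n$ normalizes an abelian $p$-subgroup $D$ of $G$, then $[D,x]$ has exponent less than $e$.
\end{quote}
This property passes to direct products, and from $G$ to $G\wr C_v$ for primes $v\ne p,q$. The goal of this section is the following result.

\begin{proposition}\label{Frobenius}
Let $U=A\rtimes\GEN t$ be a Frobenius group, where $t$ has order $q$ and $A$ is homocyclic of exponent $e$. If $q=2$ assume that $A$ is cyclic. Then $U$ embeds in $\V(\Z G)$ for some group $G$ satisfying $(*)$.
\end{proposition}

We start with a group which contains $U$ and also a second element of order $q$ that behaves as required in $(*)$.

\begin{lemma}\label{ChoiceL}
There are a group $L$ with $U\le L'$ and an element $s\in L$ of order $q$ with the following properties.
\begin{enumerate}
\item $L=L'$, or $q=2=|L:L'|$.
\item\label{Lstar} If $s$ normalizes an abelian $p$-subgroup $D$, then $[D,s]$ has exponent less than $e$.
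\item\label{Lletters} Let $\theta$ be a non-linear simple $kL$-module. Then $s$ is not a scalar on $\theta$, and if $\ell=q$ then $\theta$ has a free $\GEN s$-summand. If $\ell=p$ then $\theta$ has a free $A$-summand, and if $\ell\ne p$ then $\theta^A\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $(q,e)\ne(2,3)$. Choose $d\equiv1\bmod q$ with $d>|A|^2+1$, and a prime $r>2d+|U|$ with $r\equiv1\bmod q$. If $q=2$ we also require $r\equiv2\bmod e$. Let $L=\SL(d,r)$ and $s=\operatorname{diag}(1,\zeta,\dots,\zeta)$, where $\zeta\in\F_r^\times$ has order $q$. The holomorph of $A\times A$ embeds in $\SL(d-1,r)$, and it contains $U$ with $A=A\times1$.

If $q$ is odd then $s$ fixes every weight of $D$ on $\overline\F_r^{\,d}$, as otherwise $s$ would have $q>2$ eigenvalues. So $[D,s]=1$. If $q=2$ then $-s$ is a reflection, and every $a\in[D,s]$ is the product of $-s$ and its conjugate $-sa$. Hence the eigenvalues of $a$ are $\mu,\mu^{-1},1,\dots,1$, and the order of $a$ divides $r-1$ or $r+1$. As $e\ge5$, neither number is divisible by $e$. This proves \eqref{Lstar}.

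The perfect group $L$ is the normal closure of $s$, so $s$ is not a scalar on $\theta$. The free summands exist by Lemma~\ref{SL}. Every linear character of $A\times A$ is trivial on the image of $A$ under some automorphism of $A\times A$. This image is conjugate to $A$ in $L$, so $\theta^A\ne0$ for $\ell\ne p$.

Suppose now that $U=S_3$. Let $L=\PGL(2,9)$, let $U$ consist of the maps $x\mapsto\pm x+i$ with $i\in\F_3$, and let $s$ be the map $x\mapsto\gamma/x$ for a non-square $\gamma\in\F_9$. Then $s\notin L'$ and $s$ has no fixed point on the projective line. A non-trivial $3$-subgroup has exactly one fixed point, so \eqref{Lstar} holds.

Again $L$ is the normal closure of $s$, so $s$ is not a scalar on $\theta$. For $\ell=2$ this gives a free summand. All subgroups of order $3$ are conjugate in $L$. Considering the weights of a subgroup $C_3\times C_3$ we get $\theta^A\ne0$ for $\ell\ne3$. Also $A$ lies in an alternating group of degree $4$. For $\ell=3$ the three non-trivial weight spaces of its four-group are non-zero, and they give a free $A$-summand.
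\end{proof}

Let $S$ be a simple module of $L\wr S_m$. By Clifford's Theorem its restriction to $L^m$ is a direct sum of modules $\theta_1\otimes\dots\otimes\theta_m$, in which all the rearrangements of one sequence of simple $kL$-modules occur equally often. We regard $(\theta_1,\dots,\theta_m)$ as a random rearrangement and write $\mathbb E$ for the average. Let $j(S)$ be the number of non-linear $\theta_i$. Note that $\dim\theta_i\le|L|$.

\begin{lemma}\label{Average}
There are $c>0$ and a sequence $\eta_j\to0$, independent of $\ell$, such that the following holds for all large $m$. Let $\sigma=(s^{i_1},\dots,s^{i_m})$, where every residue modulo $q$ occurs at least $m/2q$ times among the exponents. Let $S$ be as above, $j=j(S)$ and $\nu=\nu_{\GEN\sigma}$.
\begin{enumerate}
\item\label{AvLarge} The average of $\nu(\theta_3\otimes\dots\otimes\theta_m)$, for any fixed $\theta_1$ and $\theta_2$, is at most $\eta_j$. In particular $\nu(S)\le\eta_j$.
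\item\label{AvSmall} If $j\ge1$ then $\nu(S)\le1-c$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{AvLarge} A tensor product of $q$ non-linear factors at positions with non-zero exponent has a free summand. For $\ell=q$ this follows from Lemma~\ref{ChoiceL}. For $\ell\ne q$ it follows from the Cauchy--Davenport inequality, because $\sigma$ has at least two eigenvalues on each factor. So if there are $aq$ such factors, then $\nu\le(1-|L|^{-q})^a$ by \eqref{nu}. The number of such factors is hypergeometric, with mean at least $(j-2)/3q$ and variance at most $j$. Now use Chebyshev's inequality.

\eqref{AvSmall} By \eqref{AvLarge} we may assume that $j$ is bounded by a constant $J$. Fix one non-linear factor $\theta$ and a residue $i$. With probability at least $(3q)^{-J}$, the factor $\theta$ is at a position with exponent $i$ and the other non-linear factors are at positions with exponent $0$. If $\ell=q$ or $q=2$, then $i=1$ gives a free summand of the tensor product, and we are done. Otherwise the linear factors are trivial. If $\omega\ne1$ is an eigenvalue of $s$ on $\theta$, then $\omega^i$ is an eigenvalue of $\sigma$ on the tensor product. Hence every $q$-th root of unity has multiplicity at least $(3q)^{-J}(\dim S)/|L|$ on $S$.
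\end{proof}

\begin{proofof}{Proposition~\ref{Frobenius}}
Let $H=L\wr S_m$ with $m$ large. Choose $\sigma$ with $i_1=i_2=0$ and the other exponents evenly distributed. Let $\iota:U\to H$ be the inclusion in the first coordinate, and define a class map $f:U\to H$ by
$$f(a)=\iota(a),\qquad f(at^i)=\sigma^i\qquad(a\in A,\ 0<i<q).$$
Let $G\to H$ be the extension of Heisenberg type for the set $\CC$ of all non-trivial cyclic $q$-subgroups which are not conjugate to $\GEN\sigma$. We also write $f$ for the flat lift of $f$.

\emph{Step 1: $G$ satisfies $(*)$.} The group $D$ maps injectively to $H$. By Lemma~\ref{Extension}\eqref{ExtOrder} we may assume that $x$ maps to a power of $\sigma$. Replacing $D$ by $[D,x]$ we have $D=[D,x]$, and the image of $D$ lies in $L^m$. Now apply Lemma~\ref{ChoiceL}\eqref{Lstar} in each coordinate.

\emph{Step 2: The primes $\ell\ne p$.} We work in $G$ if $\ell=q$ and in $H$ otherwise. In both cases the simple modules are those of $H$. Let $\phi_0(at^i)=\sigma^i$, lifted flatly if $\ell=q$, and let $X=[\phi_0]$.

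For a linear character $\lambda$ of $A$ let $Y_\lambda$ be the character of the $\lambda$-eigenspace of $f(A)$ on the regular module. It is projective. It depends only on the $\GEN t$-orbit of $\lambda$, because $f|_A$ is conjugate to its twist by $t$. So
$$\chi_f-\chi_X=\sum_\lambda\bigl(\ind_A^U\lambda-\ind_A^U1\bigr)\otimes Y_\lambda,$$
where $\lambda$ runs through representatives of the non-trivial orbits. This is the character of a virtual projective module $\Pi$. The negative part of $\Pi(S)$ consists of $(\dim[S,A])/q$ copies of $k(U/A)$.

If $j=j(S)=0$ then $[S,A]=0$. Otherwise, as $\theta_1$ is non-linear with probability $j/m$, Lemma~\ref{ChoiceL}\eqref{Lletters} gives
\begin{equation}\label{Room}
\frac{\dim[S,A]}{\dim S}\le\frac jm\Bigl(1-\frac1{|L|}\Bigr)<1-\nu_{\GEN\sigma}(S).
\end{equation}
To see the last inequality choose $J$ with $\eta_j<1/|L|$ for $j\ge J$. Then use Lemma~\ref{Average}\eqref{AvLarge} for $j\ge J$, and Lemma~\ref{Average}\eqref{AvSmall} and $m>J/c$ for $j<J$. Thus $X(S)$ has enough summands $k(U/A)$, and $f$ is realized over $\Z_\ell$ by Lemma~\ref{Local}.

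Take $\ell\nmid|H|$. Since \eqref{Room} is strict, $\beta_S\circ f$ contains the trivial character if $j\ge1$. If $j=0$ it is a sum of linear characters with values in $\{\pm1\}$.

\emph{Step 3: The rationals.} Let $\phi_1(u)=\iota(u)\phi_0(u)$ and let $\pr:U\to\GEN t$ be the projection. Every $u\notin A$ is conjugate to $\pr(u)$, so on $U\times H$ we have
$$\chi_f=[\phi_0]+[\phi_1]-[\phi_1\circ\pr].$$
Hence $\chi_f$ is a difference of characters of rational representations. It is a proper character by Step~2, so $f:U\to H$ is realized over $\Q$.

\emph{Step 4: The prime $\ell=p$.} Let $H_1=L\wr S_{m-1}$ be the subgroup supported on the coordinates $2,\dots,m$, and let $t_2\in H_1$ be the element $t$ placed in the second coordinate. Put $\delta_m=\max_{1\le j\le m}j\eta_j/(m-1)$, so that $\delta_m\to0$. We claim that
\begin{equation}\label{Compensator}
2[t\mapsto\sigma]-[t\mapsto t_2\sigma]
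\end{equation}
is afforded by a projective $\Z_p(\GEN t\times H_1)$-module.

Let $S'$ be a simple module of $H_1$. Recall that $t\in L'$ acts trivially on the linear $kL$-modules. So the Brauer characters of $\sigma^i$ and $(t_2\sigma)^i$ on $S'$ coincide if $j(S')=0$. In general they differ by at most $2\delta_m\dim S'$, by \eqref{nu} and Lemma~\ref{Average}\eqref{AvLarge}. If $j(S')\ge1$, every eigenvalue of $\sigma$ has multiplicity at least $c(\dim S')/q$. For $2\delta_m\le c/2q$ the claim follows. We obtain a unit $t'\in\V(\Z_pH_1)$ with $t'^q=1$ whose double action character is \eqref{Compensator}. If $j(S')\ge1$, then every $q$-th root of unity is an eigenvalue of $t'$ on $S'$ with multiplicity at least $c(\dim S')/2q$.

As $t'$ commutes with $\iota(U)$, the map $\phi(at^i)=\iota(at^i)t'^i$ is a homomorphism $U\to\V(\Z_pH)$. Let $X=[\phi]$. Then $\chi_X$ and $\chi_f$ agree at $(u,g)$ for $u\in A$, and hence on all $p$-singular elements. Let $\Pi$ be their difference as in Lemma~\ref{Local}, and let $S$ be a simple module of $H$ with $j=j(S)$.

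Fix $0<i<q$. For $a=1,2$ put $d_a=\beta_{\theta_a}(t^i)/\dim\theta_a-1$. Let $\psi$ be the Brauer character of $\sigma^i$ on $\theta_3\otimes\dots\otimes\theta_m$, divided by the dimension. By \eqref{Compensator} the Brauer character of $\Pi(S)$ at $t^i$ is
$$\dim S\cdot\mathbb E\bigl(\psi-(1+d_1)(1-d_2)\psi\bigr)=\dim S\cdot\mathbb E(d_1d_2\psi).$$
Here the terms $d_1\psi$ and $d_2\psi$ cancel, by the symmetry between the first two coordinates. The right hand side is zero if $j\le1$. In general its absolute value is at most $4(j/m)\delta_m\dim S$. The simple $kU$-modules are linear and $\Pi(S)$ has dimension $0$, so the same bounds hold for the multiplicities of the projective indecomposable modules in $\Pi(S)$.

Let $j\ge2$. The restriction of $S$ to $L\times H_1$ is a direct sum of modules $\theta\otimes S_\theta$ with $\theta$ simple. Those with $\theta$ non-linear make up a proportion $j/m$ of $S$. For these, the composition factors $S'$ of $S_\theta$ have $j(S')\ge1$. So $S_\theta$ has at least $c(\dim S_\theta)/2q$ summands $k(U/A)$ for the action of $t'$. Moreover $\theta\otimes k(U/A)=\ind_A^U\theta$ has a free summand by Lemma~\ref{ChoiceL}\eqref{Lletters}. Hence $X(S)$ has a free summand of rank at least
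$$\frac jm\cdot\frac{c\dim S}{2q|L|}.$$
For $4\delta_m\le c/(2q|L|)$, Lemma~\ref{Local} shows that $f:U\to H$ is realized over $\Z_p$.

By Steps 2--4 and Corollary~\ref{Lift}, the class map $f:U\to G$ satisfies the hypotheses of Proposition~\ref{Global}. So $G\wr C_v$ is as required for any odd prime $v\ne p,q$.
\end{proofof}

For $U=S_3$ and $n=2$, property $(*)$ says that no involution inverts an element of order $3$. So Corollary~\ref{CorS3} is already proved. The group obtained is $G\wr C_5$, where $G$ is an extension of $\PGL(2,9)\wr S_m$ by a $2$-group. By \cite[Theorem~D]{PRV} no solvable group could be used instead.

\section{Separating two primes}\label{SecTwoPrimes}

In this section $U$ is arbitrary. We let its $p$-elements and its $q$-elements live on slightly different sets of coordinates of a wreath product. As usual, $O^{q'}(W)$ is the subgroup generated by the $q$-elements of $W$, and $u_p$ is the $p$-part of $u$.

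\begin{proposition}\label{TwoPrimes}
Let $p$ and $q$ be distinct primes dividing the order of a group $U$. Then $U$ embeds in $\V(\Z G)$ for some group $G$ with the following property: for every subgroup $W$ of $G$ with $|W|\le|U|$, the group $O^{q'}(W)$ has a normal abelian Sylow $p$-subgroup.
\end{proposition}

We fix the following notation. Let $M=\F_2U$, so that $U\le\Sym(U)\le\GL(M)$. Put $d=|M|+2$. For a prime $r$ we embed $M\rtimes\GL(M)$ in the block $\SL(d-1,r)$ of $L=\SL(d,r)$. We choose first $r>|U|$ large in terms of $U$, and then a prime $m\ge r$ large in terms of $L$. Put
$$H=L\wr C_m,\qquad B=L^m,\qquad f(u)=(u_p,u,\dots,u),\qquad\epsilon=|U|(2d+|U|+2)/r.$$

Let $\CC_p$ consist of the subgroups of order $p$ of $B$ which are trivial in some coordinate. Let $\CC_q$ consist of the cyclic $q$-subgroups of $B$ which are non-trivial in every coordinate. Apply Lemma~\ref{Extension} with $n=|U|$ to get $G_p\to H$ of abelian type for $\CC_p$, and $G_q\to H$ of Heisenberg type for $\CC_q$. Call the kernels $N_p$ and $N_q$, and put $G=G_p\times_HG_q$. A subgroup of $G$ is flat if both its projections are flat. Each $\GEN{f(u)}$ is admissible for both sets, and we write $f$ also for the flat lifts to $G_p$ and to $G$.

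Let $K$ be the subgroup of $G_p$ generated by the flat subgroups lying over subgroups of $B$. It is normal in $G_p$. It maps onto $B$, because $B$ is generated by $r$-elements.

\begin{lemma}\label{AlmostFree}
Let $S$ be a simple $kG_p$-module on which $K$ acts non-trivially.
\begin{enumerate}
\item\label{AFnu} Let $E$ be a flat subgroup lying over the image of a homomorphism $u\mapsto(\alpha(u),u,\dots,u)$ defined on a subgroup of $U$. If $\ell\ne r$ then $\nu_E(S)\le\epsilon$.
\item\label{AFpos} If $\ell\nmid|U|$ then $\beta_S\circ f$ has positive scalar product with every $\chi\in\Irr(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\epsilon_0=(2d+|U|)/r$. The weights of $N_p$ on $S$ form one $H$-orbit $\Delta$. We distinguish two cases.

Suppose that $B$ acts non-trivially on $\Delta$. Then all its orbits have length at least $r$. So the trivial constituent makes up a proportion at most $1/r$ of the permutation character of $B$ on $\Delta$. Any other constituent $\theta_1\otimes\dots\otimes\theta_m$ occurs as often as each of its cyclic shifts. At least $m-1$ of these $m$ shifts have a non-trivial factor outside the first position. By Lemma~\ref{SL} and \eqref{nu}, a non-trivial element of $E$ therefore fixes a proportion at most $1/r+1/m+\epsilon_0$ of $\Delta$. The weight spaces in regular orbits form a free summand. So $\nu_E(S)\le\epsilon$, even if $\ell=r$.

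Suppose that $B$ acts trivially on $\Delta$. By Lemma~\ref{Extension}\eqref{ExtAb} and Clifford's Theorem, $S$ is a direct sum of modules for the preimage of $B$ on which the flat subgroups act as on the cyclic shifts of one simple $kB$-module $\theta_1\otimes\dots\otimes\theta_m$. All shifts occur equally often. The number $j$ of non-trivial $\theta_i$ is positive, as $K$ acts non-trivially. For $\ell\ne r$, Lemma~\ref{SL} gives $\nu_E(S)\le1/m+\epsilon_0\le\epsilon$. This proves \eqref{AFnu}.

Statement \eqref{AFpos} holds whenever $|\beta_S(f(u))|<(\dim S)/|U|$ for all $u\ne1$. As we may assume $\epsilon<1/|U|$, only the second case with $\ell=r$ remains. The group $M$ acts non-trivially on every non-trivial $\theta_i$. Hence all its non-trivial characters occur there, since $\GL(M)$ permutes them transitively. As $U$ has a regular orbit on them, $\theta_i$ has a free $U$-summand.

Choose $J$ with $(1-1/|L|)^{J-1}<1/|U|$. If $j\ge J$ we are done by \eqref{nu}. If $j<J$, then all but $j$ of the shifts have a trivial first factor. Each of these contributes to $\beta_S\circ f$ a character of $U$ containing the regular character. So the scalar product with $\chi$ is at least
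$$\chi(1)\dim S\,\Bigl(\frac{1-J/m}{|L||U|}-\frac Jm\Bigr),$$
which is positive for large $m$.
\end{proof}

\begin{proofof}{Proposition~\ref{TwoPrimes}}
\emph{Step 1: The subgroups of $G$.} Let $W\le G$ with $|W|\le|U|$. Its image $\overline W$ in $H$ lies in $B$ and, by Lemma~\ref{Extension}\eqref{ExtOrder}, contains no member of $\CC_p$ or $\CC_q$. So every $q$-element of $\overline W$ is trivial in some coordinate. Its normal closure in $\overline W$ is trivial in the same coordinate, and is therefore a $p'$-group. Hence $O^{q'}(W)$ maps to a $p'$-subgroup of $H$, and its Sylow $p$-subgroup is its intersection with $N_p$. So $G$ has the required property. So has $G\wr C_v$ for a prime $v>|U|$. It remains to check the hypotheses of Proposition~\ref{Global}.

\emph{Step 2: The rationals and the primes not dividing $|U|$.} Here we work in $G_p$, and homomorphisms to $H$ are lifted flatly. By Solomon's Induction Theorem \cite[Theorem~8.10]{Isaacs},
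\begin{equation}\label{Solomon}
1_U=\sum_Ea_E\ind_E^U1_E\qquad(a_E\in\Z),
\end{equation}
where each $E$ has a cyclic normal subgroup with a complement of coprime, prime power order. Such a group $E$ is of one of the following two kinds.

(a) $E$ has a normal $p$-complement. Let $\alpha$ be the projection onto a Sylow $p$-subgroup and $\phi(u)=(\alpha(u),u,\dots,u)$. Then $\chi_f=[\phi]$ over $E$.

(b) $E=C\rtimes E'$, where $C$ is a cyclic $p$-group and $E'$ is a $p'$-group. Let $\pr:E\to E'$ be the projection and $E_0=C_E(C)$. Every $u\in E\setminus E_0$ is conjugate to $\pr(u)$. As $C$ is semiregular on $U$, the inclusion of $C$ extends to $C\rtimes\Aut(C)\to\Sym(U)$. This gives a homomorphism $\alpha:E\to L$ with $\alpha(u)=u_p$ for $u\in E_0$. Put
$$\phi_1(u)=(\alpha(u),u,\dots,u),\qquad\phi_2(u)=(1,\pr(u),\dots,\pr(u)).$$
Treating $u\in E_0$ and $u\notin E_0$ separately we find $\chi_f=[\phi_1]-[\phi_1\circ\pr]+[\phi_2]$ over $E$.

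All these homomorphisms have $\CC_p$-admissible images. By \eqref{Solomon}, $\chi_f$ is a difference of characters of rational representations. If $K$ is trivial on $S$, then $\beta_S\circ f$ is a multiple of $1_U$. Together with Lemma~\ref{AlmostFree}\eqref{AFpos} and Lemma~\ref{Local} (with $X=0$), this shows that $f$ is realized over $\Z_\ell$ for $\ell\nmid|U|$. It also shows that $f$ is realized over $\Q$, and that $\chi\circ f$ contains $1_U$ for every $\chi\in\Irr(G_p)$.

\emph{Step 3: A first approximation at a prime $\ell$ dividing $|U|$.} Let $\Gamma=G$ if $\ell=q$ and $\Gamma=G_p$ otherwise. In both cases the simple modules are those of $G_p$. We write $K$ also for its preimage in $\Gamma$.

For $E\le U$, call an $(E\times\Gamma)$-lattice $Y$ \emph{negligible} if it is projective over $\Gamma$ and the following holds for every simple module $S$. If $K$ is trivial on $S$ then $Y(S)=0$. Otherwise $Y(S)$ has a projective summand of codimension $O(\epsilon)\dim S$. Here and below the implied constants depend only on $U$.

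Put $\psi(u)=(u,u,\dots,u)$ if $\ell=p$, and $\psi(u)=(1,u,\dots,u)$ otherwise. Call a homomorphism $\phi:E\to K$ \emph{standard} if its restriction to a Sylow $\ell$-subgroup $E_\ell$ is a flat lift of $\psi$. A $kE$-module is a summand of the module induced from its restriction to $E_\ell$. So by Lemma~\ref{AlmostFree}\eqref{AFnu}, every summand $Y$ of $[\phi]$ satisfies the second condition for being negligible.

We define a subgroup $\tilde U\le K$ mapping onto $\psi(U)$. If $\ell=p$ it is a flat lift. If $\ell=q$ it is the preimage in $K$ of a flat lift of $\psi(U)$ to $G_q$. Otherwise it is the preimage of $\psi(U)$ in $K$. In each case the kernel $N_0$ of $\tilde U\to U$ is a normal $\ell'$-subgroup of $\Gamma$, and the $\ell$-subgroups of $\tilde U$ are flat. Let $X_0=\Z_\ell(\Gamma/N_0)$, with $U=\tilde U/N_0$ acting on the left. Then $X_0(S)$ is $S$ or $0$. If $K$ is trivial on $S$, it is $S$ with trivial action of $U$.

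We claim that for standard $\phi$ the virtual lattice $[\phi]-X_0|_E$ is a difference of negligible lattices. Both terms are induced from transitive permutation modules of $E\times K$, namely those on $K$ and on $K/N_0$. After conjugating $\phi$ in $\Gamma$, the two point stabilizers have a common Sylow $\ell$-subgroup, the graph of $\phi|_{E_\ell}$.

Recall that a transitive permutation module has a unique indecomposable summand which maps onto the trivial module, its Scott module. This summand depends only on a Sylow $\ell$-subgroup of the stabilizer \cite{Broue}. So our two modules have the same Scott module. Both have $K$-coinvariants $\Z_\ell$, and hence the complements of the Scott module have zero $K$-coinvariants. The lattices induced from these complements are negligible, which proves the claim.

\emph{Step 4: The correction.} Let $E$ be as in \eqref{Solomon}. We show that, over $E$, the character $\chi_f-\chi_{X_0}$ agrees on the $\ell$-singular elements with a difference of negligible lattices. In case (a) the image of $\phi$ is admissible for both sets and its flat lift is standard, so Step~3 applies. In case (b) with $\ell=p$, the $p$-singular elements of $E$ lie in $E_0$. There $\chi_f=[\phi_1]$, and $\phi_1$ is standard.

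Consider case (b) with $\ell\ne p$. The flat lift of $\phi_2$ to $\Gamma$ is standard, and so is the flat lift $\phi_0$ of the homomorphism $f|_{E_0}$. Let $\mathcal O$ be the unramified extension of $\Z_\ell$ generated by the $|C|$-th roots of unity. For $\lambda\in\Irr(C)$ let $Y_\lambda$ be the $\lambda$-eigenspace of $C$ on $\mathcal O\otimes[\phi_0]$. It is negligible for $\lambda\ne1$, because $\phi_0(C)\le K$.

By the uniqueness of flat lifts, $\phi_0$ is conjugate in $\Gamma$ to its twist by any $w\in E$. Hence the twist of $Y_\lambda$ by $w$ is $Y_{\lambda^w}$. The group $E/E_0$ acts freely on the non-trivial $\lambda$. Put
$$Z=\bigoplus_\lambda\ind_{E_0}^EY_\lambda,$$
where $\lambda$ runs through representatives of these orbits. The isomorphism type of $Z$ does not depend on the representatives, so it is Galois invariant. Since finite division rings are commutative, an indecomposable $\Z_\ell$-lattice splits over $\mathcal O$ into a single Galois orbit of pairwise non-isomorphic indecomposable lattices. Therefore $Z$ is defined over $\Z_\ell$.

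Let $Z'$ be the inflation of $Z|_{E'}$ along $\pr$. Both $Z$ and $Z'$ are negligible, as $\ell\nmid|C|$. The character of $Z-Z'$ vanishes outside $E_0$, and over $E_0$ it equals $[\phi_0]-[\phi_0\circ\pr]$. Thus $\chi_f$ is the character of $[\phi_2]+Z-Z'$ over $E$, and Step~3 applies again.

\emph{Step 5: Conclusion.} By \eqref{Solomon} and Step~4 there are negligible $(U\times\Gamma)$-lattices $Y_+$ and $Y_-$ such that $\chi_f$ agrees with $X_0+Y_+-Y_-$ on the $\ell$-singular elements. Let $I$ be the augmentation ideal of $\Z_\ell U$. As $\Z_\ell U\otimes Y_-$ is projective, we may replace $-Y_-$ by $I\otimes Y_-$. Let $X$ be obtained from $X_0\oplus Y_+\oplus(I\otimes Y_-)$ by removing all projective summands, and let $\Pi$ correspond to $\chi_f-\chi_X$ as in Lemma~\ref{Local}.

If $K$ is trivial on $S$ then $X(S)$ is $S$ with trivial action, so $\Pi(S)=0$. Otherwise $\dim X(S)=O(\epsilon)\dim S$ by Lemma~\ref{Local}\eqref{LocalMult}. Also $|\beta_S(f(u))|\le\epsilon\dim S$ for every $\ell$-regular $u\ne1$. So the multiplicity of $P(W)$ in $\Pi(S)$, for a simple $kU$-module $W$, is
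$$\dim W\dim S\,\bigl(1/|U|+O(\epsilon)\bigr).$$
This is positive for large $r$. By Lemma~\ref{Local}, $f:U\to\Gamma$ is realized over $\Z_\ell$. Together with Step~2 and Corollary~\ref{Lift}, this gives the hypotheses of Proposition~\ref{Global} for $f:U\to G$.
\end{proofof}

\section{Non-nilpotent groups}\label{SecProof}

We use the obvious embeddings of $\V(\Z G_1)\times\V(\Z G_2)$ in $\V(\Z(G_1\times G_2))$ and of $\V(\Z G)\wr W$ in $\V(\Z(G\wr W))$. We also use the Kaloujnine--Krasner Theorem, which says that $U$ embeds in the regular wreath product $F\wr(U/F)$ for every normal subgroup $F$.

\medskip
\begin{proofof}{Theorem~\ref{Main}}
Suppose that (SIP) holds for $U$ and that a Sylow $q$-subgroup $Q$ of $U$ is not normal. By Proposition~\ref{TwoPrimes}, all the Sylow subgroups of $O^{q'}(U)$ for the primes different from $q$ are normal and abelian. So $O^{q'}(U)=A\rtimes Q$ with $A\ne1$ abelian. As this group is generated by $q$-elements, $A=[A,Q]$ and $C_A(Q)=1$.

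Let $P\ne1$ be the Sylow $p$-subgroup of $A$ for some prime $p$, let $e$ be its exponent and put $P_0=P^{e/p}$. Then $Q_0=C_Q(P_0)$ is a proper subgroup of $Q$. Define $Q_1$ by $Q_1/Q_0=\Omega_1(Z(Q/Q_0))$. The group $F=AQ_1$ is normal in $U$, because $AQ_0$ is the centralizer of $P_0$ in $O^{q'}(U)$. From now on $(*)$ refers to these $p$, $q$ and $e$, and to $n=|U|$.

Write $A$ as a direct product of indecomposable $Q_1$-invariant subgroups $A_i$. They are homocyclic of prime power order \cite[Theorem~5.2.2]{Gorenstein}. The group $F$ embeds in the direct product of $Q_1$ and the groups $F_i=A_i\rtimes Q_1/C_{Q_1}(A_i)$. The group $Q_1$ satisfies $(*)$. So does $F_i$, unless $A_i$ is a $p$-group of exponent $e$ on which $Q_1$ acts non-trivially.

In that case $\Omega_1(A_i)\le P_0$, so $Q_0$ centralizes $A_i$ and $Q_1/C_{Q_1}(A_i)$ is elementary abelian. By indecomposability each of its non-trivial elements acts without fixed points, so it has order $q$. If $q=2$ it acts by inversion, and $A_i$ is cyclic. Hence Proposition~\ref{Frobenius} applies to $F_i$. Taking direct products we find a group $G_0$ satisfying $(*)$ such that $F$ embeds in $\V(\Z G_0)$.

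Let $G=G_0\wr(U/F)$. Then $U$ embeds in $\V(\Z G)$, so by assumption we may regard $U$ as a subgroup of $G$. Let $F^*$ be the intersection of $U$ with the base group. Then $F^*$ is a normal subgroup of $U$ satisfying $(*)$, and $|U:F^*|$ divides $|U:F|$. Therefore $|F^*\cap Q|\ge|Q_1|>|Q_0|$, and there is $x\in F^*\cap Q$ which does not centralize $P_0$. The group $D=[P,x]$ lies in $F^*$ and satisfies $D=[D,x]$. It has exponent $e$, because $D^{e/p}=[P_0,x]\ne1$. This contradicts $(*)$.
\end{proofof}

\begin{remark}
Theorem~\ref{Main} reduces \emph{(SIP)} to nilpotent groups, and we do not decide that case. Our methods do not apply to it: if $U$ is nilpotent, then the class map of Section~\ref{SecTwoPrimes} is a homomorphism and $U$ lifts to a flat subgroup of $G$.
\end{remark}

\end{document}
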